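\documentclass{amsart}
\usepackage[hmargin=3cm,top=3cm,bottom=3cm,includehead]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bs}{\mathbf s}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lr}[1]{\langle #1\rangle}

\begin{document}

\title[Smoothing and exact relaxation for the Landau equation]{Smoothing of measures and the exact rate of relaxation for the spatially homogeneous Landau equation with Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nonnegative measure with finite mass and energy, other than a Dirac mass, generates a global solution of the Landau equation with Coulomb potential which is classical for all positive times. We then determine how fast solutions relax. For a normalized datum $f_0$, the relative entropy behaves like $\frac12\int(|v|^3-6t)_+^{2/3}\,df_0$, up to a stretched exponential error. In particular, $\ell\ge2$ moments give the rate $o(t^{-(\ell-2)/3})$, and this rate is optimal for every $\ell$.
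\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for Landau's model of a spatially homogeneous plasma,
\begin{equation}\label{landau}
\pa_tf=Q(f,f)=\na\cdot\big([a*f]\na f-[b*f]f\big)=[a*f]:\na^2f+8\pi f^2 .
\end{equation}
The unknown $f(t,v)\ge0$ is the density of particles with velocity $v\in\R^3$, and
\[
a(z)=|z|^{-3}\big(|z|^2\Id-z\otimes z\big),\qquad b(z)=\na\cdot a(z)=-2z|z|^{-3}.
\]

\subsection{Basic properties and notations}

We write $z=v-v_*$, $g_*=g(v_*)$ and $\lr v=(1+|v|^2)^{1/2}$, and we sum over repeated indices. Note that $|z|\le\lr v\lr{v_*}$ and $\lr v\le2\lr z\lr{v_*}$.

Let $\cP$ be the set of probability measures $f$ on $\R^3$ with $\int v\,df=0$ and $\int|v|^2df=3$. The symmetries $f\mapsto\kappa f(\kappa t,\lambda v+u)$ of \eqref{landau} bring into $\cP$ any nonnegative measure with finite mass and energy which is not a multiple of a Dirac mass. The equilibrium in $\cP$ is $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. We set
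\[
h=f-\mu,\qquad M_\ell=\int\lr v^\ell df,\qquad E_R=\int_{|v|>R}|v|^2df,\qquad H=\int f\log\frac f\mu\,dv .
\]
If $\sqrt f\in H^1_{loc}$, we put $s=\na f/f$ on $\{f>0\}$ and define the entropy dissipation and the weak form of $Q$ by
\begin{align}
D&=\frac12\iint|z|^{-3}\,|z\times(s-s_*)|^2ff_*\,dv\,dv_*,\notag\\
\lr{Q(f,f),\vp}&=-\frac12\iint a(z)(s-s_*)\cdot(\na\vp-\na\vp_*)\,ff_*\,dv\,dv_* .\label{weak}
\end{align}
Otherwise $D=+\infty$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|\lr{Q(f,f),\vp}|\le C\sqrt D\,\|\na^2\vp\|_{L^\infty}.
\end{equation}
We need four more notions.

\smallskip
\noindent$\bullet$ A weight $0<\omega\in C^2(\R^3)$ is \emph{$\Lambda$-admissible} if $|\na^j\omega|\le\Lambda\lr v^{-j}\omega$ for $j=1,2$. We set
\[
I_\omega=\int\omega|s|^2f\,dv,\qquad J_\omega=\int\omega\lr v^{-3}\big(|\na s|^2+|s|^4\big)f\,dv,
\]
so that
\begin{equation}\label{IJ}
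I_\omega^2\le J_\omega\int\omega\lr v^3f\,dv .
\end{equation}
The weight $\omega=1$ gives the Fisher information $I(f)$. Its relative version is $I(f|\mu)=\int|s+v|^2f=I(f)-3$.

\smallskip
\noindent$\bullet$ Let $d\nu=M_{-3}^{-1}\lr v^{-3}df$. By Jensen's inequality $1/8\le M_{-3}\le1$ on $\cP$. We denote by $\theta_1\ge\theta_2\ge\theta_3$ the eigenvalues of the covariance matrix of $\nu$. They are at most $8$, and they are Lipschitz functions of the integrals $\int\lr v^{-3}(1,v,v\otimes v)\,df$. They vanish exactly when $f$ is carried by a point, a line and a plane, respectively.

\smallskip
\noindent$\bullet$ A \emph{dissipative solution} with datum $f_0$ is a narrowly continuous curve $f:[0,\infty)\to\cP$ with $f(0)=f_0$ and $\sqrt D\in L^1_{loc}([0,\infty))$, such that
\begin{equation}\label{weakeq}
\int\vp(t)\,df(t)-\int\vp(0)\,df_0=\int_0^t\Big(\int\pa_\tau\vp\,df+\lr{Q(f,f),\vp}\Big)d\tau
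\end{equation}
for all $t>0$ and $\vp\in C_c^2([0,t]\times\R^3)$, and
\begin{equation}\label{entropy}
H(t)+\int_\tau^tD\le H(\tau)<\infty\qquad\text{for a.e. }\tau>0\text{ and all }t>\tau .
\end{equation}
When $f_0\in L\log L$, this class contains the $H$-solutions of \cite{Vi,CDH} which satisfy the entropy inequality from almost every time. By truncation, \eqref{CS} and the bound on the energy, \eqref{weakeq} extends to all $\vp\in C^2$ with $\na_v^2\vp$ bounded and $|\vp|+|\pa_\tau\vp|\le C\lr v^2$. Every dissipative solution has a constant $K$ such that
\begin{equation}\label{K}
H(t)\le K,\qquad\int_0^t\sqrt D\,d\tau\le K\sqrt t\qquad\text{for all }t\ge1 .
\end{equation}

\smallskip
\noindent$\bullet$ A \emph{regular solution} is the solution given by Theorem \ref{GS} below for a Schwartz datum in $\cP$ lying between two positive multiples of $\mu$. Regular solutions are dissipative. Lemma \ref{regular} in the Appendix justifies the computations that we make with them.

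\subsection{Short review of earlier results}

\

\noindent$\bullet$ {\bf Existence and uniqueness:} Villani \cite{Vi} constructed global $H$-solutions for data in $L^1_2\cap L\log L$, and Desvillettes \cite{D} showed that they are weak solutions in the usual sense. Fournier \cite{F} proved uniqueness among finite energy solutions in $L^1_tL^\infty_v$. For uniqueness in or near critical spaces, see \cite{GSun,HJL}. Measure data have been treated for hard potentials, see \cite{FH}.

\smallskip
\noindent$\bullet$ {\bf Regularity:} Partial regularity in time was proved in \cite{GGIV}. For data in $L^1_{55}\cap L\log L\cap\dot H^1$, Desvillettes, He and Jiang \cite[Theorem 1.2]{DHJ} found a monotone functional built from $H$ and $\|h\|_{\dot H^1}$. They deduced global regularity below a threshold, regularity after an explicit time $T^*$ above it, and algebraic decay of $\|h\|_{\dot H^1}$. Guillen and Silvestre later excluded blowup. We shall use the following parts of their work.

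\begin{thm}[{\cite[Theorems 1.1, 1.2, Sections 2 and 9]{GS}}]\label{GS}
{\rm(a)} A Schwartz probability density bounded above by a Maxwellian generates a unique global classical solution of \eqref{landau}. This solution is continuous and rapidly decaying in $v$, uniformly on bounded time intervals. For $t>0$ it is positive and in the Schwartz class, locally uniformly in $t$. Its Fisher information is nonincreasing.

{\rm(b)} Let $R_k=(e_k\times\sigma)\cdot\na_\sigma$. Every smooth, positive and even function $F$ on $\mathbb S^2$ satisfies
\[
\sum_k\int_{\mathbb S^2}F\,|\na_\sigma R_k\log F|^2d\sigma\ge\frac{19}4\sum_k\int_{\mathbb S^2}F\,(R_k\log F)^2d\sigma .
\]
\end{thm}

Global smooth solutions were then built for data in weighted $L^{3/2}$ \cite{GGL}, in $L^1_{18}\cap L\log L$ \cite{DGGL} and in $L^1_5\cap L\log L$ \cite{Ji}. Recently Xu \cite{Xu} proved, for smooth rapidly decaying solutions, bounds on $I_{\lr v^{-1}}$ and $\|f\|_{L^\infty}$ at positive times which depend only on the mass, energy and entropy. All these results assume finite entropy.

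\smallskip
\noindent$\bullet$ {\bf Long time behavior:} For data in $L^1_\ell\cap L\log L$, Carrapatoso, Desvillettes and He \cite{CDH} proved that $M_\ell$ grows at most linearly, and that
\begin{equation}\label{CDH}
H(t)\le C(1+t)^{-\beta}\qquad\text{if}\quad\ell>\frac{19}2,\quad\beta<\frac{2\ell^2-25\ell+57}{9(\ell-2)} .
\end{equation}
We know of no better statement for large data with polynomial moments. Carrapatoso and Mischler \cite{CM} obtained algebraic rates near equilibrium, and stretched exponential rates for large data with stretched exponential moments. For the Boltzmann equation with soft potentials, Carlen, Carvalho and Lu \cite{CCL} showed that the energy tail of the datum can make the convergence arbitrarily slow.

\smallskip
\noindent$\bullet$ {\bf Functional estimates:} Lower bounds for $D$ by weighted Fisher informations are due to \cite{D,CDH}. Their constants depend on the entropy, and the bound of \cite{CDH}, which vanishes at equilibrium, also needs $M_5<\infty$. We shall use the logarithmic Sobolev inequality \cite{Gross} and Young's inequality in the forms
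\begin{align}
\int g\log\frac g\mu&\le2\int\Big|\na\sqrt g+\frac v2\sqrt g\Big|^2&&\Big(g\ge0,\ \int g\le1\Big),\label{LSI}\\
\int g\,df&\le H+\int(e^g-1)\,\mu&&(g\ge0).\label{young}
\end{align}

\subsection{Main result}

To a datum $f_0\in\cP$ we associate the nonincreasing function
\begin{equation}\label{S}
S(t)=\frac12\int_{\R^3}\big(|v|^3-6t\big)_+^{2/3}\,df_0(v).
\end{equation}
It starts from $3/2$ and tends to $0$.

\begin{thm}\label{main}
The following statements hold.

\smallskip
\noindent{\rm(i) (Monotonicity without entropy).} Let $\omega$ be $\Lambda$-admissible and let $\theta>0$. There are $c,C>0$, depending only on $\Lambda$ and $\theta$, such that every regular solution satisfies
\begin{equation}\label{mono}
\frac d{dt}I_\omega+c\,J_\omega\le C\int\omega\lr vf\,dv
\end{equation}
at each time $t>0$ at which $\theta_2\ge\theta$. In particular, for $\omega=\lr v^{-1}$ and some $\gamma,I^*>0$ depending only on $\theta$, the functional $\gamma t-(I_\omega-I^*)_+^{-1}\in[-\infty,\infty)$ is nonincreasing as long as $\theta_2\ge\theta$.

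\smallskip
\noindent{\rm(ii) (Global regularity for all data).} Every measure $f_0\in\cP$ is the datum of a dissipative solution which is positive and classical for $t>0$. All the derivatives $\na_v^kf$ and $\pa_t\na_v^kf$ are continuous and bounded on $[\tau,\infty)\times\{|v|\le R\}$ for all $\tau,R>0$. Moreover $H(t)\le C+3\log_+(1/t)$ and, if $f_0$ is not carried by a line,
\begin{equation}\label{smoothing}
\int\lr v^{-1}\frac{|\na f(t)|^2}{f(t)}\,dv\le C\Big(1+\frac1t\Big).
\end{equation}
Here $C$ depends on $f_0$.

\smallskip
\noindent{\rm(iii) (Exact law of relaxation).} Let $f$ be any dissipative solution with datum $f_0\in\cP$, and let $\eps\in(0,1)$. Then, for all sufficiently large $t$,
\begin{equation}\label{law}
(1-\eps)\,S\big((1+\eps)t\big)-e^{-t^{1/100}}\le H(t)\le(1+\eps)\,S\big((1-\eps)t\big)+e^{-t^{1/100}} .
\end{equation}
\end{thm}

Statement (iii) determines the rate for every number of moments.

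\begin{prop}\label{rates}
Let $f$ be a dissipative solution with datum $f_0\in\cP$, and let $\ell\ge2$.

{\rm(a)} If $M_\ell(f_0)<\infty$, then $H(t)=o(t^{-(\ell-2)/3})$. In particular $H(t)\to0$ for every datum. Moreover
\begin{equation}\label{unif}
\sup_{t\ge0}M_\ell(t)+\sup_{t\ge1}t^{(\ell-2)/3}H(t)\le C,
\end{equation}
where $C$ depends only on $\ell$, $K$ and a bound for $M_\ell(f_0)$.

{\rm(b)} If $\ell>2$, then $M_\ell(f_0)<\infty$ if and only if $\int_1^\infty t^{(\ell-5)/3}H(t)\,dt<\infty$.

{\rm(c)} If $f_0(v)\sim c_0|v|^{-3-k}$ as $|v|\to\infty$, with $c_0>0$ and $k>2$, then, $\mathrm B$ being the Beta function,
\[
H(t)\sim\frac{2\pi c_0}3\,\mathrm B\Big(\frac53,\frac{k-2}3\Big)\,(6t)^{-(k-2)/3}.
\]

{\rm(d)} For every positive function $\delta(t)\to0$, there is a smooth $f_0\in\cP\cap H^1$ with $M_\ell(f_0)<\infty$ all of whose dissipative solutions satisfy $\limsup_{t\to\infty}t^{(\ell-2)/3}H(t)/\delta(t)=\infty$.
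\end{prop}

The same rate holds at the level of first derivatives.

\begin{prop}\label{strong}
Let $f$ be the solution constructed in Theorem \ref{main} {\rm(ii)}, and assume that $M_\ell(f_0)<\infty$.

{\rm(a)} If $\ell\ge3$, then $I(f(t))<\infty$ for all $t>0$, and $I(f(t)|\mu)\le Ct^{-(\ell-2)/3}$ for $t\ge1$.

{\rm(b)} If $\ell\ge9/2$, then $f\in L^\infty([\tau,\infty);L^\infty\cap H^1)$ for all $\tau>0$, and $\|h(t)\|_{H^1}^2\le Ct^{-(\ell-2)/3}$ for $t\ge1$.
\end{prop}

Since $I(f|\mu)\ge2H$, the exponent in (a) is optimal.

\subsection{Comments}

\subsubsection{\bf Comment on the comparison with earlier results}
Theorem \ref{main} removes from the main theorem of \cite{DHJ} the threshold, the waiting time $T^*$, and the assumptions on $\dot H^1$, on the entropy and on the moments above the energy. The last two assumptions are still present in the existence theorem of \cite{Ji}. The estimates of \cite{Xu} are a priori bounds and need the entropy. Proposition \ref{rates} replaces the exponent in \eqref{CDH} by the optimal one, covers the range $2\le\ell\le19/2$, and makes the moment bounds uniform in time. For $\ell=55$, the exponent for $H$ goes from about $9.92$ to $53/3$. We also get $\|h\|_{H^1}\le Ct^{-53/6}$ for data of any size, against $t^{-15/4}$ for small data in \cite[Proposition 1.2]{DHJ}.

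\subsubsection{\bf Comment on the monotonicity formula}
For $\omega=\lr v^{-1}$ and constants depending on the entropy, statement (i) is Xu's \cite[Theorem 1.2]{Xu}. A Riccati inequality for $\omega=1$ was found earlier by Ji \cite{Ji}. Our treatment of close collisions rests on the lifting of \cite{GS} and has the same ingredients as that of \cite{Xu}: a weight invariant under collisions, the decay of the local mass, and Hardy's inequality. We treat the distant collisions differently, as a linear diffusion. This allows every admissible weight, which we need for Proposition \ref{strong}. It also gives constants depending only on $\theta_2$, which we need for \eqref{smoothing}.

\subsubsection{\bf Comment on the function $S$}
It is classical in plasma physics that a fast test particle is slowed down almost deterministically \cite{Tr}. In our units the law is $\frac d{dt}|v|^3=-6$. Thus $S(t)$ is the kinetic energy of the particles which have not yet reached the thermal bulk at time $t$. Statement (iii) says that this energy accounts, to leading order, for all the relative entropy of the nonlinear solution.

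\subsubsection{\bf Comment on what is not proved}
We do not prove uniqueness for general data in $\cP$, or even in $L^1_2\cap L\log L$, and we do not prove that every dissipative solution is smooth. Statement (iii) does not depend on these questions. The exponent $1/100$ is not optimal, so \eqref{law} is not sharp for very light tails. For Gaussian tails the expected rate is $e^{-ct^{2/3}}$, see \cite{SG}. We also do not claim that the exponent in Proposition \ref{strong} (b) is optimal. Its hypothesis can be relaxed to $\ell\ge3$ by means of the $L^\infty$ bound of \cite{Xu}, on which our proofs do not rely.

\subsection{Sketch of the proof}

Fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $\lambda>0$ and $r=|z|$, set
\begin{equation}\label{split}
\alpha_0=\eta(r/\lambda)^2r^{-3},\qquad\alpha_1=r^{-3}-\alpha_0,\qquad a_j=\alpha_j\,(r^2\Id-z\otimes z).
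\end{equation}
This splits $Q(f,f)$ into a part $Q_0$ due to close collisions and a part $Q_1$ due to distant ones.

\smallskip
\noindent$\bullet$ {\bf Short times:} We take $\lambda$ small. Then $Q_1$ dissipates $J_\omega$, while $Q_0$ produces only a small multiple of it (Section \ref{sec2}). For measure data we first prove that $1+D\ge c\,e^{H/3}$ as long as $f$ stays away from Dirac masses. Hence the entropy becomes finite at once, and statement (i) applies (Section \ref{sec3}).

\smallskip
\noindent$\bullet$ {\bf Long times:} We take $\lambda$ large, and we test the equation against a function transported by the slowing down law. The operator $Q_1$ produces this law. The operator $Q_0$ is controlled by $\sqrt D$, as in the moment estimates of \cite{D,CDH}. This gives the energy of the tail from above and from below. The bulk relaxes on a shorter time scale, by an entropy dissipation inequality in which the tail energy has the sharp coefficient $1/2$ (Section \ref{sec4}).

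\section{Weighted Fisher information and the proof of statement (i)}\label{sec2}

\subsection{Decomposition of the time derivative}

In this section $f$ is a regular solution, taken at a time $t>0$ at which $\theta_2\ge\theta$, and $\lambda\le1$. The constants $c,C$ depend only on $\Lambda$, and $C_\lambda$ may also depend on $\lambda$. We have $\frac d{dt}I_\omega=I_\omega'[Q_0]+I_\omega'[Q_1]$, where
\begin{equation}\label{variation}
I_\omega'[g]=\int\omega\big(2s\cdot\na g-|s|^2g\big)=\int\omega\big(2f\,s\cdot\na(g/f)+|s|^2g\big).
\end{equation}
The lower order terms will be bounded by
\[
\cR_\omega=\int\omega\lr v^{-2}\big(1+|s|^3+|s||\na s|\big)f\,dv .
\]

\subsection{Coercivity estimate for the distant collisions}

\begin{prop}\label{far}
If $\lambda^2\le\theta/2$, then $I_\omega'[Q_1]\le-c\,\theta J_\omega+C_\lambda\cR_\omega$.
\end{prop}

\begin{proof}
Let $A=a_1*f$ and $d=\pa_{ij}A_{ij}$, so that $Q_1=A:\na^2f-d\,f$. For a unit vector $\xi$,
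\begin{equation}\label{ellip}
A\xi\cdot\xi\ge\int_{|z|\ge\lambda}\frac{|z\times\xi|^2}{|z|^3}f_*\,dv_*\ge\frac{\lr v^{-3}}8\Big(\int|z\times\xi|^2d\nu(v_*)-\lambda^2\Big)\ge\frac\theta{16}\lr v^{-3},
\end{equation}
because the last integral is at least $\theta_2+\theta_3$. From $|\na^ja_1|\le C_\lambda\lr z^{-1-j}$ and the bound on the energy we get
\begin{equation}\label{Abounds}
|A|\le C_\lambda\lr v^{-1},\qquad|\na^jA|\le C_\lambda\lr v^{-2}\quad(j=1,2,3).
\end{equation}
Differentiating $Q_1/f=A:(\na s+s\otimes s)-d$, we find
\begin{align*}
2f\,s\cdot\na(Q_1/f)+|s|^2Q_1={}&A:\na^2(f|s|^2)-d\,f|s|^2-2fA_{ij}\,\pa_is\cdot\pa_js\\
&+2fs_k\big[\pa_kA:(\na s+s\otimes s)-\pa_kd\big].
\end{align*}
We multiply by $\omega$ and integrate, moving both derivatives in the first term onto $\omega A$. By \eqref{ellip} and \eqref{Abounds},
\[
I_\omega'[Q_1]\le-\frac\theta8\int\varpi|\na s|^2f+C_\lambda\cR_\omega,\qquad\varpi=\omega\lr v^{-3}.
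\]
Finally,
\[
\int\varpi|s|^4f=-\int f\,\na\cdot(\varpi|s|^2s)\le C\int\varpi\big(|s|^2|\na s|+|s|^3\big)f .
\]
Hence $J_\omega\le C\int\varpi|\na s|^2f+C\cR_\omega$, and the result follows.
\end{proof}

\subsection{Estimate for the close collisions}

We work on $\R^6$, and $\na$ now denotes the gradient in $(v,v_*)$. Put $\alpha=\alpha_0$ and
\begin{gather*}
F=ff_*,\qquad\bs=\na\log F=(s,s_*),\qquad W=\mathrm{diag}(\omega\,\Id,\omega_*\Id),\\
B_k=(e_k\times z)\cdot(\na_v-\na_{v_*}),\qquad q_k=B_k\log F .
\end{gather*}
The field $B_k$ rotates $z$ and fixes $v+v_*$. It is linear, with an antisymmetric matrix $\Omega_k$. We set $\dot W_k=B_kW+W\Omega_k-\Omega_kW$.

\begin{lem}\label{identity}
One has
\[
2I_\omega'[Q_0]=-\sum_k\iint F\Big\{2\alpha\,W\na q_k\cdot\na q_k+2q_k\,W\na q_k\cdot\na\alpha+\dot W_k\bs\cdot\big(2\alpha\na q_k+2q_k\na\alpha+\alpha q_k\bs\big)\Big\}.
\]
\end{lem}

\begin{proof}
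Let $G=\alpha\sum_kB_k^2F$. Since $F$ is smooth and even in $z$, the functions $q_k$ and $B_k^2F$ are $O(r^2)$ and their gradients are $O(r)$. So all the integrands below are $O(r^{-2})$ near $z=0$, and are integrable. The function $G$ is symmetric in $(v,v_*)$, and $\int G\,dv_*=Q_0$. By \eqref{variation},
\[
2I_\omega'[Q_0]=\iint\big(2W\bs\cdot\na G-(W\bs\cdot\bs)\,G\big).
\]
We fix $k$ and drop it from the notation. For vector fields $P,P'$, put $\mathcal LP=BP+\Omega^TP$. Then $\mathcal L\na\phi=\na B\phi$ and
\[
B(WP\cdot P')=(\dot WP+W\mathcal LP)\cdot P'+WP\cdot\mathcal LP' .
\]
In particular $\mathcal L\bs=\na q$, $\mathcal L\na\alpha=0$ and $\na B^2F=\mathcal L\big(F(q\bs+\na q)\big)$. Also $B^2F=B(Fq)$. We integrate by parts along $B$ on each sphere $\{v+v_*,\ r\text{ fixed}\}$, where $\alpha$ is constant. This gives
\begin{align*}
\iint2\alpha\,W\bs\cdot\na B^2F&=-2\iint\alpha F\,(\dot W\bs+W\na q)\cdot(q\bs+\na q),\\
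\iint2(W\bs\cdot\na\alpha)\,B^2F&=-2\iint Fq\,(\dot W\bs+W\na q)\cdot\na\alpha,\\
-\iint\alpha\,(W\bs\cdot\bs)\,B^2F&=\iint\alpha Fq\,(\dot W\bs+2W\na q)\cdot\bs .
\end{align*}
The lemma is the sum of these identities over $k$.
\end{proof}

\begin{prop}\label{near}
If $\lambda$ is small enough, depending only on $\Lambda$, then $I_\omega'[Q_0]\le C\lambda J_\omega+C_\lambda\cR_\omega$.
\end{prop}

\begin{proof}
Write $z=r\sigma$, use $(v+v_*,r,\sigma)$ as coordinates, and define
\[
X=\alpha\sum_k|\na q_k|^2,\quad X_r=2\alpha\sum_k(\pa_rq_k)^2,\quad X_\sigma=\frac{2\alpha}{r^2}\sum_k|\na_\sigma q_k|^2,\quad Y=\frac\alpha{r^2}\sum_kq_k^2 .
\]
Then $X\ge X_r+X_\sigma$. The weight $\bar\omega=\omega(\frac{v+v_*}2)$ is constant on each sphere, $F$ is even in $\sigma$, and $q_k=2R_k\log F$. Theorem \ref{GS} (b) therefore gives
\begin{equation}\label{sphere}
\iint\bar\omega FY\le\frac2{19}\iint\bar\omega FX_\sigma .
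\end{equation}
On $\{r\le\lambda\}$ we have $|q_k|\le Cr|\bs|$ and
\begin{equation}\label{errors}
|W-\bar\omega\,\Id|+|\dot W_k|\le C\bar\omega\,\frac r{\lr v},\qquad\Big|\na\alpha+\frac{3\alpha}r\na r\Big|\le C_\lambda\sqrt\alpha\,\mathbf 1_{r\ge\lambda/2}.
\end{equation}

Consider the first two terms of Lemma \ref{identity}, with $W$ replaced by $\bar\omega\,\Id$ and $\na\alpha$ by $-3\alpha\na r/r$. Since $\na q_k\cdot\na r=2\pa_rq_k$, their contribution is
\[
\iint\bar\omega F\Big(-2X+\frac{12\alpha}r\sum_kq_k\pa_rq_k\Big)\le\iint\bar\omega F\Big(-2X+\frac32X_r+12Y\Big)\le-\frac12\iint\bar\omega FX,
\]
by \eqref{sphere} and $24/19<3/2$. By \eqref{errors} and $\alpha\le r^{-3}$, all the remaining terms are bounded by
\[
\iint_{r\le\lambda}\bar\omega F\Big\{C\lambda(X+Y)+C_\lambda\big(\sqrt X|\bs|+|\bs|^2\big)+\frac C{\lr v}\big(\sqrt X+\sqrt Y\big)\big(r^{-1/2}|\bs|+r^{1/2}|\bs|^2\big)\Big\}.
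\]
For small $\lambda$, Young's inequality and \eqref{sphere} allow us to absorb $X$ and $Y$. Using also $r^{-1}|\bs|^2\le\lambda|\bs|^4+\lambda^{-1}r^{-2}$ and the symmetry in $(v,v_*)$, we obtain
\[
I_\omega'[Q_0]\le\iint_{r\le\lambda}\omega ff_*\Big\{C\lambda\lr v^{-2}|s|^4+C_\lambda\big(|s|^2+r^{-2}\big)\Big\}.
\]
For fixed $v_*$, Hardy's inequality applied to a truncation of $\sqrt f$ gives
\[
\int_{r\le1}r^{-2}f\,dv\le C\int_{r\le2}(1+|s|^2)f\,dv .
\]
On $\{r\le2\}$ the weights $\omega$ and $\omega_*$ are comparable, and $\int_{r\le2}f_*\,dv_*\le C\lr v^{-2}$ by the bound on the energy. Integration in $v_*$ completes the proof.
\end{proof}

\subsection{End of the proof of statement (i)}

Fix $\lambda=\lambda(\Lambda,\theta)$ so small that Propositions \ref{far} and \ref{near} apply and $C\lambda\le c\theta/2$. Then $\frac d{dt}I_\omega+\frac12c\theta J_\omega\le C_\lambda\cR_\omega$. Observe that
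\[
\frac{|s|^3}{\lr v^2}=\Big(\frac{|s|^4}{\lr v^3}\Big)^{3/4}\lr v^{1/4},\qquad\frac{|s||\na s|}{\lr v^2}=\Big(\frac{|\na s|^2}{\lr v^3}\Big)^{1/2}\Big(\frac{|s|^4}{\lr v^3}\Big)^{1/4}\lr v^{1/4}.
\]
Hence $\cR_\omega\le\eps J_\omega+C_\eps\int\omega\lr vf$ for every $\eps>0$, which proves \eqref{mono}. When $\omega=\lr v^{-1}$, \eqref{IJ} reads $I_\omega^2\le4J_\omega$ and the right side of \eqref{mono} is constant. The monotonicity then follows from Lemma \ref{ode}. \qed

\section{Entropy dissipation and the proof of statement (ii)}\label{sec3}

\subsection{Lower bounds for the dissipation}

As in \cite{D,CDH}, we recover $s$ from the cross product $z\times(s-s_*)$. We do so by orthogonal projections in $L^2(\nu\otimes\nu)$. This uses no moment above the energy and shows how the constants degenerate.

\begin{prop}\label{diss}
Let $f\in\cP$ satisfy $D<\infty$. Then, with an absolute constant $C$,
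\begin{equation}\label{diss1}
\|\lr v^{-3}f\|_{L^3}\le C\theta_1^{-1}(1+D)^2,\qquad e^{H/3}\le C\theta_1^{-1/2}(1+D).
\end{equation}
If moreover $H\le K$, then $\theta_3\ge c_K>0$, and there are $\beta\in\R$ and $u\in\R^3$ such that
\begin{equation}\label{diss2}
|\beta|+|u|\le C_K,\qquad\int\lr v^{-3}|s+\beta v-u|^2f\,dv\le C_KD .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: projections.} Since $|z|\le\lr v\lr{v_*}$,
\[
\iint|z\times(s-s_*)|^2d\nu\,d\nu_*\le CD .
\]
By Fubini's theorem, $(v-v_*)\times s(v)$ belongs to $L^2(\nu)$ for three non-aligned values of $v_*$. Taking differences, we see that $s\in L^2(\nu)$.

Let $\bar v$ and $\bar s$ be the $\nu$-averages of $v$ and $s$, and put $y=v-\bar v$, $\tilde s=s-\bar s$. Choose the axes so that $\int y_iy_j\,d\nu=\theta_i\delta_{ij}$; in this proof repeated indices are not summed. Write $\tilde s=Ny+s^\perp$, where $N$ is a matrix and the components of $s^\perp$ are orthogonal to affine functions in $L^2(\nu)$. Then
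\[
z\times(s-s_*)=\big[y\times\tilde s+y_*\times\tilde s_*\big]-\big[y\times Ny_*+y_*\times Ny\big]-y\times s^\perp_*-y_*\times s^\perp .
\]
Subtract from this function its average in $v$, and then from the result its average in $v_*$. This operation is defined on $L^1$ and contracts $L^2(\nu\otimes\nu)$. It annihilates the first bracket and preserves the other three terms, which are mutually orthogonal. Since $\int|y\times\xi|^2d\nu\ge2\theta_3|\xi|^2$, we get
\begin{equation}\label{proj}
\theta_3\int|s^\perp|^2d\nu+\sum_{i,j}\theta_i\theta_j\,|e_i\times Ne_j+e_j\times Ne_i|^2\le CD .
\end{equation}
On the other hand, $\na\log\lr v^{-3}$ is bounded, so an integration by parts gives
\begin{equation}\label{N}
|\bar s|\le C,\qquad\theta_jN_{ij}=\int s_iy_j\,d\nu=-\delta_{ij}+O(\theta_j^{1/2}).
\end{equation}

\emph{Step 2: proof of \eqref{diss1}.} By \eqref{proj} and \eqref{N}, $\int|s|^2d\nu\le C(1+D)/\theta_3$. We claim that
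\begin{equation}\label{ratio}
\theta_1/\theta_3\le C(1+D).
\end{equation}
We may assume that $\theta_3/\theta_1$ is smaller than an absolute constant of our choice. Then $\theta_3$ is small too, and \eqref{N} gives $|N_{11}-N_{33}|\ge1/(2\theta_3)$. The second component of $e_1\times Ne_3+e_3\times Ne_1$ is $N_{11}-N_{33}$, so \eqref{ratio} follows from \eqref{proj}.

Thus $\int|s|^2d\nu\le C\theta_1^{-1}(1+D)^2$. Sobolev's inequality for $\lr v^{-3/2}\sqrt f$ gives the first bound in \eqref{diss1}. The second one follows from it, by the inequalities of Jensen and H\"older:
\begin{equation}\label{interp}
\int f\log f\le\frac{15}4\log\|f\|_{L^{15/11}},\qquad\|f\|_{L^{15/11}}\le M_2^{3/5}\,\|\lr v^{-3}f\|_{L^3}^{2/5}.
\end{equation}

\emph{Step 3: proof of \eqref{diss2}.} The set $\{f\in\cP:H\le K\}$ is relatively weakly compact in $L^1$. The function $\theta_3$ is continuous and positive on its closure, so $\theta_3\ge c_K$. The linear map $N\mapsto(e_i\times Ne_j+e_j\times Ne_i)_{i,j}$ vanishes exactly when $\xi\times N\xi=0$ for all $\xi$, that is, on the multiples of $\Id$. With $\beta=-\frac13\mathrm{tr}\,N$, \eqref{proj} thus gives $|N+\beta\,\Id|^2\le C_KD$. Take $u=\bar s+\beta\bar v$. Then $s+\beta v-u=s^\perp+(N+\beta\,\Id)y$, and \eqref{diss2} follows from \eqref{proj} and \eqref{N}.
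\end{proof}

\subsection{Appearance of the entropy}

Let $f_0\in\cP$. We restrict it to $\{|v|\le n\}$, mollify it at scale $1/n$, and restore the normalization by a multiplication and an affine change of variables. For large $n$ this gives $g_n\in C_c^\infty\cap\cP$. Let $f^n$ be the regular solution with datum $f_0^n=(1-\frac1n)g_n+\frac1n\mu$. Then $f_0^n\to f_0$ narrowly, and $M_\ell(f_0^n)$ is bounded whenever $M_\ell(f_0)<\infty$.

\begin{lem}\label{approx}
The following bounds hold uniformly for large $n$. One has $H(f^n(t))\le C+3\log_+(1/t)$ for $t>0$, and
\begin{equation}\label{modulus}
\int_0^t\sqrt{D(f^n)}\,d\tau\le C\sqrt{t\log(e/t)}\qquad(0<t\le1).
\end{equation}
Property \eqref{K} holds. For $t\ge\tau>0$, one has $\theta_3(f^n(t))\ge c_\tau$ and $I_{\lr v^{-1}}(f^n(t))\le C_\tau$. If $f_0$ is not carried by a line, then $f^n$ satisfies \eqref{smoothing}.
\end{lem}

\begin{proof}
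A measure in $\cP$ is not a Dirac mass, so $\theta_1(f_0)>0$. Let $t_n\in(0,1]$ be the largest time up to which $\theta_1(f^n)\ge\theta_1(f_0)/2$. On $(0,t_n]$, the identity $H'=-D$ and \eqref{diss1} give $3(e^{-H/3})'\ge c-e^{-H/3}$. Hence $H(t)\le C+3\log(1/t)$ there, and
\[
\int_{t/2}^t\sqrt D\le\sqrt{t\,H(t/2)}\le C\sqrt{t\log(e/t)} .
\]
Summing over dyadic intervals, we get \eqref{modulus} for $t\le t_n$. By \eqref{CS} with $\vp=\lr v^{-3}(1,v,v\otimes v)$, it follows that
\begin{equation}\label{thetacont}
|\theta_j(f^n(t))-\theta_j(f^n_0)|\le C\sqrt{t\log(e/t)}\qquad(t\le t_n).
\end{equation}
Since $\theta_j(f_0^n)\to\theta_j(f_0)$, we have $t_n\ge t_0$ for some $t_0>0$ independent of $n$. For $t\ge t_0$ we use $H(t)+\int_{t_0}^tD=H(t_0)\le C$. This proves the bound on $H$, together with \eqref{modulus} and \eqref{K}.

Proposition \ref{diss} now bounds $\theta_3$, and hence $\theta_2$, from below for $t\ge\tau/2$. Statement (i) and Lemma \ref{ode} then bound $I_{\lr v^{-1}}$ for $t\ge\tau$. If $\theta_2(f_0)>0$, then \eqref{thetacont} bounds $\theta_2$ from below near $t=0$ as well. In that case Lemma \ref{ode} applies on $(0,\infty)$ and gives \eqref{smoothing}.
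\end{proof}

\subsection{End of the proof of statement (ii)}

\emph{Step 1: local regularity.} Fix $\tau,R>0$. The bounds of this step hold on $[\tau,\infty)\times\{|v|\le R\}$, uniformly in $n$; each one uses the previous one on a larger set. By Lemma \ref{approx} and Sobolev's inequality, $f^n$ is bounded in $L^\infty_tL^3_v$. Since its mass is $1$, $a*f^n$ is bounded in $L^\infty_tW^{1,6}_v$ and $b*f^n$ in $L^\infty_tL^6_v$. By \eqref{ellip}, $a*f^n$ is uniformly elliptic.

The De Giorgi--Nash--Moser estimates \cite[Chapter III]{LSU}, applied to the divergence form of \eqref{landau}, bound $f^n$ in a H\"older space. Next we apply to the nondivergence form the interior Schauder estimates for coefficients which are H\"older continuous in $v$ only \cite{Br}. They bound $f^n$ in $L^\infty_tC_v^{2,\delta}$ for some $\delta>0$. Locally in $v$, $a*f^n$ is at least as regular as $f^n$. We can therefore differentiate the equation in $v$ and iterate. This bounds every $\na_v^kf^n$, and then every $\pa_t\na_v^kf^n$ by the equation.

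\emph{Step 2: the limit.} Along a subsequence, $f^n$ and its $v$-derivatives converge locally uniformly on $(0,\infty)\times\R^3$. By tightness, so do $a*f^n$ and its $v$-derivatives. The limit $f$ is a classical solution with the stated regularity, with mass $1$ and energy at most $3$. It is positive by the strong maximum principle. By Fatou's lemma it inherits the bounds on $D$ and $I_{\lr v^{-1}}$. By \eqref{CS} and \eqref{modulus}, $f(t)\to f_0$ narrowly as $t\to0$.

Since $\int\lr v^{-1}|\na f|\le I_{\lr v^{-1}}^{1/2}$, the symmetrization leading to \eqref{weak} is legitimate for compactly supported $\vp$. As $\sqrt D$ is integrable near $t=0$, we get \eqref{weakeq}. The test functions $v$ and $|v|^2$ then show that $f(t)\in\cP$.

It remains to check \eqref{entropy}. For $t>0$, the sequence $f^n(t)$ is tight, and it is bounded in $L^{15/11}$ by \eqref{interp}. The inequality
\[
|f\log f|\le Cf^{6/5}+|v|f+Ce^{-|v|/2}
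\]
then shows that $\int_{|v|>R}|f^n\log f^n|\to0$ as $R\to\infty$, uniformly in $n$. Hence $H(f^n(t))\to H(f(t))$. The bound on $H$ passes to the limit, and \eqref{entropy} follows from Fatou's lemma. \qed

\section{Slowing down and the proof of statement (iii)}\label{sec4}

In this section $f$ is an arbitrary dissipative solution, and $K$ is as in \eqref{K}.

\subsection{Estimate for the fast particles}

Let $T$ be a large parameter, and let
\[
L=T^{15/16},\qquad T^{31/32}\le\rho\le T,\qquad e_T=T\exp\big(-\tfrac13T^{1/32}\big).
\]
We replace $x_+^{2/3}$ by the smooth function $\psi(x)=\big[L\log(1+e^{x/L})\big]^{2/3}$. Direct differentiation gives
\begin{equation}\label{psi1}
0<\psi'\le\frac{C\psi}{L+x_+},\qquad|\psi''|\le\frac{C\psi'}{L+x_+}.
\end{equation}
Since $L\log(1+e^{(x-\rho/2)/L})\le x_++Le^{-\rho/(2L)}$, we also have
\begin{equation}\label{psi2}
\psi(x)\ge x_+^{2/3},\qquad\psi(x-\rho/2)\le x_+^{2/3}+e_T .
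\end{equation}

\begin{prop}\label{tail}
Let $\eps\in(0,1)$. There is $T_0=T_0(\eps,K)$ such that, for $T\ge T_0$, $\rho$ as above and $0\le t\le T$,
\begin{align}
\frac12\int\psi(|v|^3-\rho)\,df(t)&\le(1+\eps)\,S\Big((1-\eps)t+\frac\rho{12}\Big)+e^{-T^{1/50}},\label{tailup}\\
\frac12\int\psi(|v|^3-\rho)\,df(t)&\ge(1-\eps)\,S\Big((1+\eps)t+\frac\rho6\Big)-e^{-T^{1/50}}.\label{taillow}
\end{align}
\end{prop}

\begin{proof}
The constants $C$ in this proof are absolute. We use the splitting \eqref{split} with $\lambda=\log T$. For $\kappa=6(1\pm\eps)$ and $0\le\tau\le t$, put
\[
x=|v|^3-\rho-\kappa(t-\tau),\qquad\vp(\tau,v)=\psi(x),\qquad\Phi(\tau)=\int\vp(\tau)\,df(\tau).
\]
The function $\vp$ has a bounded Hessian and is admissible in \eqref{weakeq}. We have $|v|^3\le13T+x_+$. Treating separately $|v|^3\le26T$ and $|v|^3>26T$, we find $|v|^j/(L+x_+)\le CT^{j/3}/L$ for $j=1,2$. By \eqref{psi1},
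\begin{equation}\label{phibounds}
|v|^2|\psi''|\le\frac{CT^{2/3}}L\psi',\qquad|\na\vp|\le\frac{CT^{2/3}}L\vp,\qquad|\na^2\vp|\le\frac{CT^{4/3}}{L^2}\vp .
\end{equation}

\emph{Step 1: close collisions.} For large $T$, \eqref{phibounds} gives $|\na\log\vp|\le1/\lambda$. So the values of $\vp$ on a segment of length at most $\lambda$ are comparable, and
\[
|\na\vp-\na\vp_*|^2\le C|z|^2\,T^{8/3}L^{-4}\,\vp\vp_*\qquad(|z|\le\lambda).
\]
The Cauchy--Schwarz inequality in \eqref{weak} yields
\[
|\lr{Q_0,\vp}|\le\Gamma(\tau)\,\Phi(\tau),\qquad\Gamma=C\sqrt{\lambda D}\;T^{4/3}L^{-2}.
\]
By \eqref{K}, $\int_0^t\Gamma\le CK\sqrt{\log T}\,T^{-1/24}$, which tends to $0$.

\emph{Step 2: distant collisions.} We integrate by parts in \eqref{weak}. To justify this, insert a cutoff depending only on $|v|^2+|v_*|^2$; it is annihilated by $a_1(\na_v-\na_{v_*})$ and can be removed by dominated convergence. We get $\lr{Q_1,\vp}=\int\mathcal A\vp\,df$, where
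\begin{align*}
\mathcal A\vp&=\int\big(a_1:\na^2\vp-4\alpha_1z\cdot\na\vp\big)f_*\,dv_*\\
&=6\psi'\int\alpha_1|v|\,(|v_*|^2-|v|^2)f_*\,dv_*+\Big(9|v|^2\psi''+\frac{3\psi'}{|v|}\Big)\int\alpha_1|z\times v_*|^2f_*\,dv_* .
\end{align*}

Suppose first that $|v|^3\ge\rho/2$. If $|v_*|\le|v|/2$, then $\alpha_1=|z|^{-3}$ and
\[
\alpha_1|v|\,(|v_*|^2-|v|^2)=-1+O(|v_*|/|v|).
\]
If $|v_*|>|v|/2$, the left side is at most $\alpha_1|z||v|(|v|+|v_*|)\le C|v_*|^2/\lambda^2$ in absolute value. The first integral is therefore $-1+O(|v|^{-1}+\lambda^{-2})$. The second integral is at most $6/\lambda$. By \eqref{phibounds},
\[
\pa_\tau\vp+\mathcal A\vp=\big(\kappa-6+o(1)\big)\psi'\qquad(|v|^3\ge\rho/2),
\]
where $o(1)$ tends to $0$ as $T\to\infty$, uniformly in all the other variables.

If $|v|^3\le\rho/2$, then $\vp\le e_T$ by \eqref{psi2}. The kernels $a_1$ and $\alpha_1z$ are bounded, so \eqref{psi1} and \eqref{phibounds} give $|\pa_\tau\vp+\mathcal A\vp|\le Ce_T$.

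\emph{Step 3: conclusion.} For large $T$ and almost every $\tau$, we have shown that
\[
\Phi'\le\Gamma\Phi+Ce_T\quad\text{if }\kappa=6(1-\eps),\qquad\Phi'\ge-\Gamma\Phi-Ce_T\quad\text{if }\kappa=6(1+\eps).
\]
By \eqref{psi2},
\[
2S\Big(\frac{\kappa t+\rho}6\Big)\le\Phi(0)\le2S\Big(\frac{\kappa t}6+\frac\rho{12}\Big)+e_T .
\]
Both estimates follow from Gronwall's lemma, since $Te_T=o(e^{-T^{1/50}})$.
\end{proof}

\subsection{Estimate for the bulk}

The next inequality is a version of \cite[Corollary 1.1]{CDH} with no fifth moment and with the sharp coefficient in front of $E_R$.

\begin{prop}\label{bulk}
Let $f\in\cP$ satisfy $H\le K$. Then, for $R\ge2$ and with $C=C(K)$,
\[
H\le CR^3D+\Big(\frac12+\frac CR\Big)E_R+CE_R^2+Ce^{-R/2}.
\]
\end{prop}

\begin{proof}
Since $H\le K$, we may assume that $D\le1$. Take $\beta,u$ from \eqref{diss2}, and put $w=s+\beta v-u$. Let $0\le\chi\le1$ be smooth, equal to $1$ for $|v|\le R$ and to $0$ for $|v|\ge2R$, with $|\na\chi|\le2/R$. Integration by parts and the normalization of $f$ give
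\[
\int\chi\,wf=-u+O(E_R),\qquad\int\chi\,(w\cdot v)f=3(\beta-1)+O(E_R).
\]
By \eqref{diss2}, $\int_{|v|\le2R}|w|^2f\le CR^3D$. So both left sides are $O(\sqrt{R^3D})$. This bounds $|u|$ and $|\beta-1|$, and yields
\[
\int_{|v|\le2R}|s+v|^2f\le C(R^3D+E_R^2).
\]
We apply \eqref{LSI} to $g=\chi^2f$. The functions $\na\chi$ and $\chi^2\log\chi^2$ are bounded and vanish for $|v|\le R$. Therefore
\[
\int\chi^2f\log\frac f\mu\le C\big(R^3D+E_R^2+R^{-2}E_R\big).
\]
For the remaining part, note that $f\log_+f\le|v|f+e^{-|v|}f^3$, as one sees by comparing $f$ with $e^{|v|}$. Hence
\[
\int(1-\chi^2)f\log\frac f\mu\le\int_{|v|>R}\Big(\frac{|v|^2}2+3+|v|\Big)f+Ce^{-R/2}\|\lr v^{-3}f\|_{L^3}^3 .
\]
The last norm is bounded by \eqref{diss1}. Adding the two estimates completes the proof.
\end{proof}

\subsection{End of the proof of statement (iii)}

Let $\eps\in(0,\frac12]$, $T=t$ and $\rho=t^{31/32}$. Throughout, $t$ is large in terms of $\eps$ and $K$.

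\emph{Lower bound.} We apply \eqref{young} to $g=\frac{1-\eps}2\psi(|v|^3-\rho)$. By \eqref{psi2}, $g\le e_T$ for $|v|^3\le\rho/2$, and $g\le\frac{1-\eps}2|v|^2+1$ everywhere. Thus
\[
\int(e^g-1)\mu\le Ce_T+C\int_{|v|^3>\rho/2}e^{-\eps|v|^2/2}dv\le e^{-t^{1/50}} .
\]
Together with \eqref{taillow}, this gives
\begin{equation}\label{lower}
H(t)\ge(1-\eps)^2S\big((1+2\eps)t\big)-e^{-t^{1/100}}.
\end{equation}

\emph{Upper bound.} Let $R^3=t^{63/64}$ and $\bar S=S((1-\eps)^2t)$. For $|v|>R$ we have $|v|^2\le(1-\rho/R^3)^{-2/3}\psi(|v|^3-\rho)$. So \eqref{tailup} gives
\[
\tfrac12E_R(\tau)\le(1+2\eps)\bar S+2e^{-t^{1/50}}\qquad\text{for }(1-\eps)t\le\tau\le t .
\]
By Proposition \ref{bulk}, on this interval we have
\[
H(\tau)\le\Delta\,D(\tau)+G,\qquad\text{where}\quad\Delta=CR^3,\quad G=(1+3\eps)\bar S+C\bar S^2+Ce^{-t^{1/50}}.
\]
Suppose that $[\tau,\tau+\Delta]$ lies in the interval and that \eqref{entropy} holds from $\tau$. Then
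\[
H(\tau+\Delta)-G\le\frac1\Delta\int_\tau^{\tau+\Delta}(H-G)\le\int_\tau^{\tau+\Delta}D\le H(\tau)-H(\tau+\Delta),
\]
that is, $H(\tau+\Delta)-G\le\frac12(H(\tau)-G)$. For almost every starting point, \eqref{entropy} holds from all the times $\tau+j\Delta$. We can thus iterate at least $\eps t/\Delta-2=\eps t^{1/64}/C-2$ times. Since $H\le K$, we arrive at
\begin{equation}\label{upper}
H(t)\le(1+3\eps)\bar S+C(K)\bar S^2+e^{-t^{1/100}}\qquad\text{for }t\ge t_*(\eps,K).
\end{equation}
As $\bar S\to0$ and $\eps$ is arbitrary, \eqref{lower} and \eqref{upper} imply \eqref{law}. \qed

\section{Optimal rates: proofs of Propositions \ref{rates} and \ref{strong}}

\subsection{Proof of Proposition \ref{rates}}

(a) We have
\[
2S(t)\le(6t)^{-(\ell-2)/3}\int_{|v|^3>6t}|v|^\ell df_0 .
\]
Both assertions on $H$ follow from \eqref{upper} with $\eps=\frac12$, from $S\le\frac32$ and from \eqref{K}.

We turn to the moments, for $\ell>2$. Let $R_1^3=2\max(t,T_0(\frac12,K))$. For $R\ge R_1$ we use \eqref{tailup} with $T=\rho=R^3/2$, and get
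\[
E_R(t)\le CS(R^3/24)+Ce^{-(R^3/2)^{1/50}}\le CE_{R/2}(0)+Ce^{-(R^3/2)^{1/50}}.
\]
It follows that
\[
\int_{|v|>R_1}|v|^\ell df(t)=R_1^{\ell-2}E_{R_1}(t)+(\ell-2)\int_{R_1}^\infty R^{\ell-3}E_R(t)\,dR\le CM_\ell(f_0).
\]
This is enough for bounded $t$. For large $t$ we have $R_1^3=2t$, and we apply \eqref{young} to $g=\frac14R_1^{2-\ell}|v|^\ell\mathbf 1_{|v|\le R_1}$. Since $e^g-1\le ge^{|v|^2/4}$, we obtain
\[
\int_{|v|\le R_1}|v|^\ell df(t)\le4R_1^{\ell-2}H(t)+C\le C .
\]

(b) By Fubini's theorem and scaling, $\int_0^\infty t^{(\ell-5)/3}S(t)\,dt=c_\ell\int|v|^\ell df_0$ with $0<c_\ell<\infty$. We conclude by \eqref{law}.

(c) The substitution $|v|^3=6ty$ gives
\[
S(t)\sim\frac{2\pi c_0}3(6t)^{-(k-2)/3}\int_1^\infty(y-1)^{2/3}y^{-1-k/3}dy .
\]
The integral equals $\mathrm B(\frac53,\frac{k-2}3)$. It remains to let $\eps\to0$ in \eqref{law}.

(d) Choose $t_j\to\infty$ such that $\delta_j:=\max(\delta(t_j),1/t_j)\le4^{-j}$. Put the mass $m_j=c\,2^j\delta_jt_j^{-\ell/3}$ in a unit ball whose center has modulus $(20t_j)^{1/3}+1$, using translates of a fixed smooth profile. The sum of these bumps belongs to $H^1$, and its moment of order $\ell$ is $O(c)$. For small $c$, adding a suitable Gaussian gives an element $f_0$ of $\cP$. Then $S(\frac32t_j)\ge\frac12m_jt_j^{2/3}$. By \eqref{law} with $\eps=\frac12$, we get $H(t_j)\ge\frac c8\,2^j\delta_jt_j^{-(\ell-2)/3}$ for large $j$. \qed

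\subsection{Proof of Proposition \ref{strong}}

By Fatou's lemma it suffices to prove the bounds for the regular solutions $f^n$, uniformly in $n$. We drop the index $n$. By Lemma \ref{approx}, estimate \eqref{unif} is uniform in $n$, and so is \eqref{mono} on each interval $[\tau,\infty)$.

(a) Take first $\omega=1$. Since $M_3$ is bounded, \eqref{IJ}, \eqref{mono} and Lemma \ref{ode} bound $I(f)$ on $[\tau,\infty)$ for all $\tau>0$. Now let $t\ge4$, $R=t^{1/3}$ and
\[
\omega=\Big(\frac{\lr v^2}{\lr v^2+R^2}\Big)^{\ell/2}.
\]
This weight is $\Lambda$-admissible with $\Lambda$ independent of $R$. For $j=1,3$ we have $\omega\le(\lr v/R)^{\ell-j}$, and hence $\int\omega\lr v^jf\le CR^{j-\ell}$ at all times. By \eqref{IJ} and \eqref{mono},
\[
I_\omega'+cR^{\ell-3}I_\omega^2\le CR^{1-\ell}\qquad\text{on }[1,\infty),
\]
where the prime now denotes the time derivative. Lemma \ref{ode} gives $I_\omega\le CR^{2-\ell}$ on $[t/2,t]$.

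Choose a time in $[t/2,t]$ at which $D\le2H(t/2)/t\le CR^{-1-\ell}$, and take $\beta,u$ from \eqref{diss2}. The field $s+v$ is orthogonal in $L^2(f)$ to the constants and to $v$. Moreover $\omega\ge2^{-\ell/2}$ for $|v|\ge R$. At the chosen time we thus have
\[
I(f|\mu)\le\int|s+\beta v-u|^2f\le CR^3D+CI_\omega+CE_R\le CR^{2-\ell}.
\]
By Theorem \ref{GS} (a), this bound persists at time $t$.

(b) Take $\omega=\lr v^{3/2}$. Since $M_{9/2}$ is bounded, \eqref{IJ}, \eqref{mono} and Lemma \ref{ode} give $I_\omega(t)+\int_t^{t+1}J_\omega\le C_\tau$ for $t\ge\tau$. On the unit ball centered at any $v_0$, it follows that
\[
\|\sqrt f\|_{H^1}^2\le C\lr{v_0}^{-3/2},\qquad\|\sqrt f\|_{H^2}^2\le C\lr{v_0}^{3/2}(1+J_\omega).
\]
Agmon's inequality $\|g\|_{L^\infty}^2\le C\|g\|_{H^1}\|g\|_{H^2}$ yields $\|f\|_{L^\infty}\le C(1+J_\omega)^{1/2}$. Hence $\int_t^{t+1}\|f\|_{L^\infty}\le C_\tau$. By the maximum principle for \eqref{landau},
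\[
\|f(t)\|_{L^\infty}\le\|f(t')\|_{L^\infty}\exp\Big(8\pi\int_{t'}^t\|f\|_{L^\infty}\Big)\qquad(t'<t).
\]
Averaging over $t'\in[t-\tau,t]$, with $\tau\le1$, we bound $f$ on $[2\tau,\infty)\times\R^3$.

Finally, let $\zeta=\sqrt f-\sqrt\mu$. Then
\[
\frac14I(f|\mu)=\int\Big|\na\zeta+\frac v2\zeta\Big|^2=\int\Big(|\na\zeta|^2+\frac{|v|^2}4\zeta^2-\frac32\zeta^2\Big).
\]
Since $\|\zeta\|_{L^2}^2\le H\le\frac12I(f|\mu)$, we get $\|\lr v\zeta\|_{L^2}^2\le CI(f|\mu)$. Now $h^2\le2(1+\|f\|_{L^\infty})\zeta^2$ and $\na h=(s+v)f-vh$. Therefore
\[
\|h\|_{H^1}^2\le C(1+\|f\|_{L^\infty})\,I(f|\mu),
\]
and we conclude by (a). \qed

\section{Appendix}

\subsection{Behavior of regular solutions at infinity}

\begin{lem}\label{regular}
Let $f$ be a regular solution, and let $0<\tau<T$. Then $c\mu\le f\le C\mu$ on $[0,T]\times\R^3$. Moreover $|\na^kf|\le C_{k,\eps}\,e^{\eps|v|^2}f$ on $[\tau,T]\times\R^3$, for all $k\ge1$ and $\eps>0$.
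\end{lem}

\begin{proof}
Let $A=a*f$. Since $a(z)z=0$, we have $Av\cdot v\le\int|v_*|^2|z|^{-1}f_*\,dv_*$, which is bounded on $[0,T]\times\R^3$. So are $A$ and $f$. Hence $|A:\na^2\mu+8\pi f\mu|\le C\mu$. The first claim follows by comparing $f$ with multiples of $e^{\pm Ct}\mu$ in the linear equation $\pa_tg=A:\na^2g+8\pi fg$. For the second claim, use the interpolation inequality $\|\na^kf\|_{L^\infty}\le C\|f\|_{L^\infty}^{1-k/m}\|f\|_{C^m}^{k/m}$ on unit balls, with $m$ large.
\end{proof}

Consequently the product of $f$ with any polynomial in $v$ and in the derivatives of $\log f$ has Gaussian decay. This justifies the integrations by parts of Section \ref{sec2} and the identity $H'=-D$. The constants of Lemma \ref{regular} enter none of our estimates.

\subsection{A differential inequality}

\begin{lem}\label{ode}
Let $\gamma,Y>0$, and let $y\in C^1((t_0,t_1))$ satisfy $y'+\gamma y^2\le\gamma Y^2$. Then $\gamma t-(y-Y)_+^{-1}$ is nonincreasing, and $y(t)\le Y+\frac1{\gamma(t-t_0)}$.
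\end{lem}

\begin{proof}
Where $y>Y$, we have $y'\le-\gamma(y-Y)^2<0$. So the set $\{y>Y\}$ is empty or an interval with left endpoint $t_0$. On it, the positive function $(y-Y)^{-1}$ has derivative at least $\gamma$.
\end{proof}

\end{document}
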